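\documentclass[conference]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\intg}{\mathbb{Z}}
\newcommand{\rel}{\mathbb{R}}
\newcommand{\rat}{\mathbb{Q}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\alg}{\overline{\mathbb{Q}}}
\newcommand{\src}{\mathbf{S}}
\newcommand{\tgt}{\mathbf{T}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\places}{\mathcal{V}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Reachability in Diagonalisable\\ Linear Dynamical Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
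\maketitle

\begin{abstract}
Given a matrix $M\in\rat^{d\times d}$ and semialgebraic sets $\src,\tgt\subseteq\rel^d$, we ask whether the orbit of some point of $\src$ visits $\tgt$ at least $m$ times. Even for diagonalisable $M$ and $m=1$, this includes the Positivity Problem for simple linear recurrence sequences, which is open beyond order nine. We prove that the case $m=1$ is decidable, in all dimensions at once, for the diagonalisable matrices whose eigenvalues lie in any fixed multiplicative group of finite rank. Thus reachability is decidable for each diagonalisable matrix, and Positivity is decidable at all orders for simple sequences with roots in such a group. For arbitrary $m$ we obtain decidability for each orthogonal matrix, and for each diagonalisable matrix in the plane. The algorithms depend on the group through two integers that we do not know how to compute. They rest on a computable lower bound for sums of $S$-units, derived from Faltings' product theorem. Without diagonalisability, we show that the problem is undecidable for $m=3$, and that Hilbert's tenth problem over $\rat$ reduces to the case $m=2$.
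\end{abstract}

\section{Introduction}
A \textbf{linear dynamical system} is a matrix $M\in\rat^{d\times d}$ acting on row vectors. The \textbf{orbit} of $\vp\in\rel^d$ is the set
\begin{align*}
\mathcal O_M(\vp)=\{\vp M^n : n\in\nat\}.
\end{align*}
Such a system is a program loop without branching, and the first thing one wants to know about it is whether an initial state can lead to a bad state. In the \textbf{Multiple Reachability Problem} the input consists of $M$, semialgebraic sets $\src,\tgt\subseteq\rel^d$ and a multiplicity $m\in\nat$. The question is whether
\begin{align*}
|\mathcal O_M(\vp)\cap\tgt|\ge m\quad\text{for some }\vp\in\src .
\end{align*}
The case $m=1$ is the \textbf{Reachability Problem}. When $\src$ is a point and $\tgt$ is a halfspace, this becomes the complement of the \textbf{Positivity Problem}, which asks whether all terms of a linear recurrence sequence are non-negative.

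The known algorithms stop at low dimension. Reachability is decidable for $d\le3$~\cite{AOW}. Positivity is decidable up to order five~\cite{OWlow}, and up to order nine for \textbf{simple} sequences, those without repeated characteristic roots~\cite{OWsimple}. Karimov, Kelmendi, Ouaknine and Worrell~\cite{KKOW} proved that multiple reachability is undecidable for $m=9$, and that it is decidable in the plane for rotations and for halfplane targets. Their undecidability proof needs a Jordan block, and they ask what happens for diagonalisable matrices, which are the generic ones.

For diagonalisable matrices the obstacle is already present when $m=1$. One has to know the sign of an exponential sum whose largest terms may almost cancel. The Subspace Theorem shows that severe cancellation happens only finitely often, but it gives no bound on when it last happens.

\subsection{Contributions}
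We overcome this obstacle for every fixed spectrum. A subgroup $\Gamma$ of $\alg^\times$ has \textbf{finite rank} if the size of its multiplicatively independent subsets is bounded; the largest such size is the rank. An example is the group of all algebraic numbers that have a power among the $S$-units of a given number field. Write $\mathcal D(\Gamma)$ for the class of diagonalisable rational matrices, of all dimensions, whose non-zero eigenvalues lie in $\Gamma$.

\begin{theorem}\label{thm:main}
Let $\Gamma\subseteq\alg^\times$ be a group of finite rank. The Reachability Problem is decidable for matrices in $\mathcal D(\Gamma)$. In particular, the Positivity Problem is decidable for simple linear recurrence sequences of arbitrary order whose characteristic roots lie in $\Gamma$.
\end{theorem}

Every diagonalisable matrix belongs to some $\mathcal D(\Gamma)$. So each one has an algorithm that decides reachability for all semialgebraic sources and targets. The same holds for model checking an orbit against monadic second-order specifications (Corollary~\ref{cor:mso}).

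\begin{theorem}\label{thm:multiple}
Let $\Gamma\subseteq\alg^\times$ be a group of finite rank. The Multiple Reachability Problem is decidable for matrices in $\mathcal D(\Gamma)$
(i)~if $\{|\gamma|:\gamma\in\Gamma\}$ has rank at most one, or
(ii)~if $\Gamma\subseteq\rel$ and $\Gamma$ has rank at most two.
\end{theorem}

Part~(i) covers each orthogonal matrix, in any dimension and with any number of independent angles. The two parts together cover each diagonalisable $2\times2$ matrix.

These algorithms are not uniform in $\Gamma$. Each contains two integers, depending on $\Gamma$, whose existence we prove but whose values we cannot compute. Hence we do not decide the Positivity Problem, or the Skolem Problem, when the roots are unrestricted.

Our last result shows that Theorem~\ref{thm:multiple} fails without diagonalisability, and lowers the multiplicity needed for undecidability.

\begin{theorem}\label{thm:undecidable}
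(i)~There are a matrix, all of whose eigenvalues have modulus one, and a hyperplane target for which multiple reachability with $m=3$ is undecidable.
(ii)~Hilbert's tenth problem over $\rat$ reduces to multiple reachability with $m=2$ and hyperplane targets.
\end{theorem}

A recent preprint~\cite{OpenAI} gives a negative solution to Hilbert's tenth problem over $\rat$. By that result and part~(ii), multiple reachability is undecidable already for two visits. Nothing else in this paper depends on~\cite{OpenAI}.

\subsection{Proof and Algorithm Overview}
Let $G$ be a multiplicative group with $r$ independent generators. Our main tool, Theorem~\ref{thm:units}, says that a sum of elements of $G$ with no vanishing subsum is not much smaller than its largest term. The new feature is that the constant in the bound is a computable function of the number of terms and of the required precision.

Informally, a \emph{cancellation at scale $h$} is a sum of elements of $G$, with exponents of size about $h$, that is exponentially smaller than its largest term. Roth's method shows that cancellations cannot occur at many widely separated scales. In the usual versions, ``many'' grows as the sums get longer or the exponential rate gets weaker. We prove that the number of scales is bounded in terms of $G$ alone. The reason is a count. The monomials whose values have nearly equal exponents make up a fraction $\tau^r$ of all monomials. Vanishing to relative order $\tau$ along $r+1$ hypersurfaces uses up only a fraction $\tau^{r+1}$.

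This bound lets us search. Among the chains of well-separated cancellations that exist at arbitrarily high levels of complexity, there is a maximal length. Knowing that length, an algorithm looks for such a chain. Once it has found one, no cancellation can occur at a much larger scale, because it would extend the chain.

For the decision procedures, quantifier elimination turns an instance into sign conditions on exponential sums in $m$ integer variables. Away from a computable finite set of hyperplanes, each sum has the sign of its dominant part. The dominant parts do not grow along some direction, and Kronecker's theorem then removes a variable.

\subsection{Example}
Let $M$ be the $5\times5$ block diagonal matrix with blocks
\begin{align*}
\frac15\begin{pmatrix}3&4\\-4&3\end{pmatrix},\qquad
\frac1{13}\begin{pmatrix}5&12\\-12&5\end{pmatrix},\qquad \frac12 ,
\end{align*}
and let $\theta_1,\theta_2$ be the two rotation angles. Start from $(1,0,1,0,1)$. For a polynomial $P$ and $k\in\nat$, the target $0<P(x_1,x_3)^{2k}<x_5$ is reached exactly when
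\begin{align*}
0<|P(\cos n\theta_1,\cos n\theta_2)|<2^{-n/2k}
\end{align*}
for some $n$. Each pair $(P,k)$ admits only finitely many such $n$. However, Baker's method does not bound the distance from the orbit to a general curve $P=0$, and the Subspace Theorem supplies a separate ineffective threshold for each of the infinitely many pairs. Theorem~\ref{thm:main} gives one algorithm for all of them.

\subsection{Related Work}
The ineffective form of Theorem~\ref{thm:units}, for fixed coefficients, is due to Evertse~\cite{Ev84} and to van der Poorten and Schlickewei~\cite{PS}. The moving-target theorem of Ru and Vojta~\cite{RV} lets the coefficients vary, but keeps the number of terms and the precision fixed. Quantitative versions of the Subspace Theorem bound the number of exceptional scales in terms of these two parameters~\cite{EF}; see~\cite{Nou} for recent counting results on recurrences. Effective results for $S$-unit equations reach five terms, and then only over at most three places~\cite{BB}.

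Our auxiliary polynomial follows the method of Vojta~\cite{Vojta} and Faltings~\cite{Fal}, applied to the Subspace Theorem in~\cite{FW}. For points lying on a subvariety of a torus, R\'emond~\cite{Rem} uses a number of scales that depends on the dimension of the subvariety. We need a number that is independent of the dimension, for points that are only close to a subvariety. The search argument is in the spirit of the nonspeedup theorem of recursion theory~\cite{BGGO}.

Passing to dominant parts and applying Kronecker's theorem is the method by which Ouaknine and Worrell decided \emph{ultimate} positivity of simple sequences~\cite{OWult}. It was extended to prefix-independent specifications in~\cite{AKKOW}. Both results avoid the unknown threshold by ignoring a finite prefix. Positivity oracles are used in its place in~\cite{KKNOW}. The way we lift solutions from dominant parts resembles the pumping argument for Presburger arithmetic with two powers in~\cite{KLNOW}. The conditional algorithm for the Skolem Problem in~\cite{LOW} also contains finitely much unknown data, but it assumes a Cram\'er-type conjecture.

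The undecidability proof of~\cite{KKOW} spends one visit on each unknown of a Diophantine equation. It therefore improves with the number of unknowns, for which see~\cite{Sun}, but it would need undecidability in two unknowns to reach $m=2$. We extract any number of unknowns from two visits. For a non-linear map, Bell~\cite{Bell} has shown that one visit suffices.

\section{Definitions and Basic Properties}\label{sec:defs}
We take $\nat=\{1,2,\ldots\}$ and $\alg\subset\com$. A set is \textbf{semialgebraic} if it is first-order definable in the ordered field $\rel$; subsets of $\com^k$ are regarded as subsets of $\rel^{2k}$. Quantifiers can be eliminated effectively~\cite{Tarski}. For an integer vector $n$ we write $|n|$ for its maximum norm, and for an integer polynomial $P$ we write $|P|$ for the largest absolute value of a coefficient.

Let $\hgt$ denote the absolute logarithmic Weil \textbf{height}. We use its standard estimates for sums, products and values of polynomials~\cite[Chapter~1]{BG}. Absolute values on a number field $K$ are normalised to extend the usual ones on $\rat$. Liouville's inequality then reads
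\begin{align}\label{eq:liouville}
\big|\log|\alpha|_v\big|\le[K:\rat]\hgt(\alpha),\qquad\alpha\in K^\times .
\end{align}

Fix a number field $K\subset\com$ and multiplicatively independent $g_1,\ldots,g_r\in K^\times$, with $r\ge1$. Let $G$ be the group they generate, and put $\nrm{g_1^{a_1}\cdots g_r^{a_r}}=\max_i|a_i|$. Let $\places$ consist of the archimedean places of $K$ and the places at which some $g_i$ is not a unit. There is a constant $c_0$ such that, for $x\in G$,
\begin{align}\label{eq:norm}
\hgt(x)\le c_0\nrm x,\qquad \nrm x\le c_0\max_{v\in\places}\big|\log|x|_v\big| .
\end{align}
The second inequality holds because, by Northcott's theorem, $x\mapsto(\log|x|_v)_{v\in\places}$ embeds $G$ as a discrete subgroup of $\rel^{\places}$. Constants that depend only on $K$ and the $g_i$ are regarded as known.

A \textbf{character} is a homomorphism $\chi:\intg^s\to G$, given by an integer matrix of exponents. A \textbf{power sum} is a finite sum $f=\sum c_\chi\chi$ with $c_\chi\in\alg$, and $\supp f$ is the set of $\chi$ with $c_\chi\ne0$.

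We call $G$ \textbf{split} if every $g_i$ either is a real number greater than one or has modulus one, and the first kind occurs. Then $G=G_+\times G_1$, where the factors are generated by the two kinds. In this case $\overline\chi$ and $|\chi|$ are characters whenever $\chi$ is. A power sum is \textbf{real} if $c_{\overline\chi}=\overline{c_\chi}$ for all $\chi$. A \textbf{system} in $s$ variables is a finite conjunction of conditions $f(n)=0$ and $f(n)>0$, where each $f$ is a real power sum and $n$ ranges over $\intg^s$. By quantifier elimination, a semialgebraic condition on the values of finitely many characters is effectively a disjunction of systems.

\begin{proposition}\label{prop:reduction}
For every group $\Gamma\subseteq\alg^\times$ of finite rank there is a split group $G$ with the following property. From an instance of multiple reachability with $M\in\mathcal D(\Gamma)$ and multiplicity $m$, one can compute finitely many systems in $m$ variables, such that the instance is positive if and only if one of them has a solution. The rank of $G_+$ is the larger of $1$ and the rank of $\{|\gamma|:\gamma\in\Gamma\}$, and $G_1$ is trivial if $\Gamma\subseteq\rel$.
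\end{proposition}
\begin{proof}
Let $G_+$ be generated by a maximal independent set of moduli $|\gamma|>1$, or by $2$ if there are none. Let $G_1$ be generated by a maximal independent set of numbers $\gamma/|\gamma|$. Every element of $\Gamma$ has a positive power in $G$. So by searching we find $q\in\nat$ such that the non-zero eigenvalues of $M^q$ lie in $G$, together with their exponents.

For $1\le a\le q$ and $n\ge0$, the entries of $M^{qn+a}$ are real power sums in $n$. The condition $n\ge0$ can be written as $\rho^n\ge1$, for a generator $\rho$ of $G_+$. Finally, the tuples of matrices $(V_1,\ldots,V_m)$ for which some $\vp\in\src$ makes $\vp V_1,\ldots,\vp V_m$ distinct points of $\tgt$ form a semialgebraic set. Substitute $V_i=M^{qn_i+a_i}$, for each choice of $a_1,\ldots,a_m$.
\end{proof}

\section{Hilbert's Tenth Problem and Two Visits}
This section proves Theorem~\ref{thm:undecidable}; the later sections do not use it. Let $F\in\intg[X_1,\ldots,X_k]$ be non-constant, and let $P(X_0,\ldots,X_k)$ be its homogenisation, of degree $\delta\ge1$. Choose multiplicatively independent $\lambda_0,\ldots,\lambda_k\in\rat(i)$ of modulus one. For instance, take $\lambda_j=\varpi_j/\overline{\varpi_j}$, where the $\varpi_j$ are Gaussian primes above distinct split primes. Let $\phi_j(n)\in(-\pi,\pi]$ be the argument of $\lambda_j^n$.

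The unknowns will be read from the determinants
\begin{align*}
D_j=b\,\phi_j(a)-a\,\phi_j(b),\qquad a,b\in\nat .
\end{align*}
Since $\phi_j(n)\equiv n\phi_j(1)\pmod{2\pi}$, we have $D_j\in2\pi\intg$. If $a$ divides $b$, then $D_j\in2\pi a\intg$.

\begin{lemma}\label{lem:dense}
One can compute $C\in\nat$ with the following property. For every integer $q\ge2$ and every $\psi\in\rel^{k+1}$, there is $a\in\{1,\ldots,q^C\}$ such that each $\phi_j(a)$ is within $q^{-2}$ of $\psi_j$ modulo $2\pi$.
\end{lemma}
\begin{proof}
By Baker's theorem~\cite{BW}, there is a computable $c$ with $|\lambda^w-1|\ge(2|w|)^{-c}$ for all non-zero $w\in\intg^{k+1}$. Hence $|\sum_{a\le A}\lambda^{aw}|\le2(2|w|)^c$ for all $A$. Apply the Erd\H os--Tur\'an--Koksma inequality~\cite[Theorem~1.21]{DT}, cut off at a small power of $A$. It shows that the first $A$ points $(\phi_j(a))_j$ have discrepancy at most $c'A^{-1/c'}$, with $c'$ computable. For $A=q^C$ and $C$ large, this is less than the normalised volume of a cube of side $2q^{-2}$.
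\end{proof}

Put $J=C+2$ and $s_j(n)=\operatorname{Im}\lambda_j^n$. We first require that, for all $j$ and for $n\in\{a,b\}$,
\begin{align}\label{eq:small}
a<b,\quad 2^J\le b,\quad \operatorname{Re}\lambda_j^n>0,\quad b\,|s_j(n)|^J\le1 .
\end{align}
Then $|s_j(n)|\le1/2$ and $\phi_j(n)=\arcsin s_j(n)$. Let $\mathcal A$ consist of the terms of degree less than $J\nu$ in the Taylor series of $\arcsin$, and put
\begin{align*}
\widetilde D_j=b\,\mathcal A(s_j(a))-a\,\mathcal A(s_j(b)).
\end{align*}
The Taylor coefficients lie in $[0,1]$, so $|\widetilde D_j-D_j|\le4b^{1-\nu}$. Also $|D_j|\le2\pi b$ and $b\ge2$. We can therefore compute $\nu$ such that \eqref{eq:small} implies
\begin{align}\label{eq:error}
|\widetilde D_j-D_j|<\tfrac12,\qquad|P(\widetilde D)-P(D)|<1 .
\end{align}
The remaining conditions, the second of which involves a third integer $c$, are
\begin{align}
&|P(\widetilde D)|<1,\qquad \widetilde D_0>1,\label{eq:rational}\\
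&b=a(c-b),\qquad \widetilde D_0<7a.\label{eq:integral}
\end{align}

\begin{lemma}\label{lem:encode}
The polynomial $F$ has a rational zero if and only if some $a,b\in\nat$ satisfy \eqref{eq:small} and \eqref{eq:rational}. It has an integer zero if and only if some $a,b,c\in\nat$ satisfy \eqref{eq:small}, \eqref{eq:rational} and \eqref{eq:integral}.
\end{lemma}
\begin{proof}
($\Leftarrow$) By \eqref{eq:error} and \eqref{eq:rational} we have $|P(D)|<2$ and $D_0>0$. As $P(D)\in(2\pi)^\delta\intg$, it vanishes. So $(D_j/D_0)_{j\ge1}$ is a rational zero of $F$. If \eqref{eq:integral} holds too, then $a$ divides $b$, and $D/2\pi a$ is an integer vector. Its coordinate $D_0/2\pi a$ lies strictly between $0$ and $2$, so the zero is integral.

($\Rightarrow$) Let $x\in\intg^{k+1}$ satisfy $P(x)=0$ and $x_0\ge1$, with $x_0=1$ in the integral case. For large $q$, Lemma~\ref{lem:dense} gives $a\le q^C$ with $|\phi_j(a)-2\pi x_j/q|\le q^{-2}$ for all $j$. Put $b=qa$ and $c=b+q$. Then
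\begin{align*}
\phi_j(b)=q\phi_j(a)-2\pi x_j,
\end{align*}
so $D=2\pi a x$. All the angles $\phi_j(a),\phi_j(b)$ are $O(1/q)$, and $q\le b\le q^{J-1}$. Hence \eqref{eq:small} holds for large $q$. The other conditions follow from \eqref{eq:error}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Consider the row vector
\begin{align*}
z(n)=(1,n,\operatorname{Re}\lambda_0^n,\operatorname{Im}\lambda_0^n,\ldots,\operatorname{Re}\lambda_k^n,\operatorname{Im}\lambda_k^n).
\end{align*}
We have $z(n)=z(0)M_0^n$, where $M_0$ is block diagonal with one shear and $k+1$ rotations. Take $m=2$ for rational zeros and $m=3$ for integer zeros. The conditions of Lemma~\ref{lem:encode} are polynomial in $z(a),z(b),z(c)$. They define a semialgebraic set $\Omega$ of $m$-tuples $u=(u_1,\ldots,u_m)$, and we may require the $u_i$ to be distinct. The question is whether some $u\in\Omega$ has every $u_i$ of the form $z(n)$ with $n\in\nat$.

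Let $z_1$ denote the first coordinate of $z$. The form
\begin{align*}
H_u(z)=\prod_{i=1}^m\nrm{z-z_1u_i}_2^2
\end{align*}
vanishes at $z(n)$ exactly when $z(n)$ is one of the $u_i$. Write it as $\vp(u)\,(z^{\otimes2m})^\top$, with $\vp(u)$ polynomial in $u$. Then
\begin{align*}
H_u(z(n))=\vp(u)\,M^n\,\mathbf h^\top,
\end{align*}
where $M=(M_0^{\otimes2m})^\top$ and $\mathbf h=z(0)^{\otimes2m}$. So $F$ has a zero of the required kind if and only if some point of $\src=\vp(\Omega)$ is on the hyperplane with normal $\mathbf h$ at $m$ distinct times. Appending a shear block that counts time makes the visited points distinct. This proves~(ii).

The matrix and the hyperplane depend only on $k$ and $m$, and the eigenvalues have modulus one. Hilbert's tenth problem over $\intg$ is undecidable for some fixed $k$~\cite{Jones}, which proves~(i).
\end{proof}

\section{Sums of Units}\label{sec:units}
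We keep $K$, $G$ and $\places$ as in Section~\ref{sec:defs}; here $G$ need not be split. This section proves the following.

\begin{theorem}\label{thm:units}
There is a computable function $B(k,\varepsilon)$, of $k\in\nat$ and rational $\varepsilon>0$, with the following property. Let $x_1,\ldots,x_k\in G$ and $c_1,\ldots,c_k\in K$, and suppose that no non-empty subsum of $\sum c_ix_i$ vanishes. Then, for all $v\in\places$,
\begin{multline*}
\log\Big|\sum_ic_ix_i\Big|_v\ \ge\ \log\max_i|x_i|_v-\varepsilon\max_i\nrm{x_i}\\
-B(k,\varepsilon)\big(1+\max_i\hgt(c_i)\big).
\end{multline*}
\end{theorem}

\subsection{Cancellations}
We describe potential counterexamples in a form that allows induction on the number of variables.

\begin{definition}
Let $L,N\in\nat$. An \textbf{$(L,N)$-cancellation} consists of an integer $h\ge N$ (its \textbf{scale}), an integer $0\le t\le L$ (its \textbf{dimension}), a place $v\in\places$, a point $y\in G^t$, and a Laurent polynomial
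\begin{align*}
Q=\sum_{u\in E}c_uX^u,\qquad\emptyset\ne E\subseteq[-L,L]^t\cap\intg^t,
\end{align*}
with all $c_u\in K^\times$, such that:
\begin{itemize}
\item[(C1)] $\hgt(c_u)\le h/N$ for all $u\in E$;
\item[(C2)] $\nrm{y_i}\le Lh$ for all $i$, and $\nrm{y^{u-u'}}\ge h/L$ for all distinct $u,u'\in E$;
\item[(C3)] $|Q(y)|_v\le e^{-h/L}\max_{u\in E}|y^u|_v$.
\end{itemize}
\end{definition}

An $(L,N)$-cancellation is also an $(L',N')$-cancellation whenever $L'\ge L$ and $N'\le N$. By \eqref{eq:liouville}, there is none of dimension zero if $N>[K:\rat]L$. It is decidable whether given data form a cancellation: the conditions compare algebraic numbers with non-zero rational powers of $e$, which are transcendental.

In the next two subsections, the constants implied by $O$ and $\ll$ are computable from $L$ alone. Since $h\ge N$, every such constant is $O(h/N)$.

\subsection{From Small Values to Relations}
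Let $F$ be a polynomial in blocks of variables $X_1,\ldots,X_k$, and fix $d_1,\ldots,d_k\in\nat$. The \textbf{weight} of a multi-index $i$ is $\sum_jo_j/d_j$, where $o_j$ is the sum of its entries in block $j$. The \textbf{index} of $F$ at a point is the least weight of an $i$ such that $\partial^iF$ does not vanish there. We use Faltings' product theorem~\cite[Section~3]{Fal}, in the explicit form due to Evertse~\cite[Section~1, Corollary]{Ev95}.

\begin{theorem}[Faltings, Evertse]\label{thm:product}
Given $k\ge2$, $t\in\nat$ and a rational $\sigma>0$, one can compute $C_0$ such that the following holds. Suppose that each block has between $1$ and $t$ variables, and that $d_j\ge C_0d_{j+1}$ for $j<k$. Let $F\ne0$ have integer coefficients and degree at most $d_j$ in $X_j$. If $F$ has index at least $\sigma$ at an algebraic point $(y_1,\ldots,y_k)$, then for some $j$ there is a non-zero $R\in\intg[X_j]$ with $R(y_j)=0$,
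\begin{align*}
\deg R\le C_0,\qquad d_j\log|R|\le C_0(d_1+\log|F|).
\end{align*}
\end{theorem}

The cited statement places the point on a product of projective subvarieties, at least one of them proper. It bounds their degrees, the degree of their field of definition, and $d_j$ times the height of the $j$th factor in this way. To obtain $R$, specialise the Chow form of a proper factor to the equation of a hypersurface containing it, and take the norm to $\rat$.

\begin{proposition}\label{prop:relation}
Given $L$, one can compute $C\in\nat$ such that the following holds for all $N\ge C$. Suppose that we have $r+1$ $(L,N)$-cancellations of positive dimension at the same place $v$, with points $y_j$ and scales $h_j$, where $h_{j+1}\ge Ch_j$. Then for some $j$ there is a non-zero integer polynomial $R$ with
\begin{align}\label{eq:relation}
R(y_j)=0,\qquad\deg R\le C,\qquad\log|R|\le Ch_j/N .
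\end{align}
\end{proposition}
\begin{proof}
Extend $|\cdot|_v$ to $\alg$. We assume throughout that $N$ exceeds a bound computable from $L$.

\emph{Step 1: a nearby zero.} Consider one cancellation $(h,t,v,y,Q)$. After multiplying $Q$ by a monomial, we have $E\subseteq[0,2L]^t$. Put $b_i=(2L+1)^{i-1}$ and $\Delta=(2L+1)^L$. The integers $\langle u,b\rangle$, for $u\in E$, are distinct and at most $\Delta$. So the coefficients of
\begin{align*}
q(Z)=Q(y_1Z^{b_1},\ldots,y_tZ^{b_t})
\end{align*}
are the numbers $c_uy^u$. By (C1) and \eqref{eq:liouville}, the largest has absolute value at least $e^{-O(h/N)}\max_u|y^u|_v$. If $q_0$ is the leading coefficient of $q$, then all coefficients are at most $2^\Delta|q_0|_v\prod_\zeta\max(1,|\zeta|_v)$ in absolute value, where $\zeta$ runs over the roots of $q$. Since $q(1)=Q(y)$, condition (C3) gives
\begin{align*}
\prod_\zeta\frac{|1-\zeta|_v}{\max(1,|\zeta|_v)}\le e^{-h/2L}.
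\end{align*}
Hence some root satisfies $|1-\zeta|_v\le2e^{-h/(2L\Delta)}$. Put $z_i=y_i\zeta^{b_i}$ and $\kappa=1/(4L\Delta)$. Then $Q(z)=0$ and
\begin{align}\label{eq:near}
|y_i/z_i-1|_v\le e^{-\kappa h}\le\tfrac12\qquad(1\le i\le t).
\end{align}
Take the norm of $Q$ from $K$ to $\rat$ and clear denominators. This gives a non-zero integer polynomial $P$ with $P(z)=0$, $\deg P\ll1$ and $\log|P|\ll h/N$.

From now on, $t_j$, $y_j$, $z_j$ and $P_j$ are the data of the $j$th cancellation, and $y$ and $z$ are the concatenated points.

\emph{Step 2: the monomials.} Let $c_1\ge1$ be a constant, chosen in Step~4. Let $\tau\in(0,1)$ be a rational, chosen in Step~3, and put $\eta=\tau/c_1$. The implied constants in Steps 2--4 depend on neither. Choose a common multiple $D$ of the $h_j$ so large that all $d_j=D/h_j$ are at least $1/\tau$. Note that $d_j\le d_1\le D/N$.

Consider the monomials $X^u$ whose exponents in block $j$ are less than $d_j$. There are $\mathcal N=\prod_jd_j^{t_j}$ of them, and $\nrm{y^u}\ll D$ by (C2). A cube of side $O(D)$ in $\rel^r$ is covered by $O(\eta^{-r})$ cubes of side $\eta D$. So there are a set $U$ of these exponents and an element $x_0\in G$ such that
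\begin{align}\label{eq:slab}
|U|\gg\eta^r\mathcal N,\qquad\nrm{y^u/x_0}\le\eta D\quad(u\in U).
\end{align}

\emph{Step 3: the auxiliary polynomial.} We first expand monomials in powers of $P=P_j$. Give the $i$th variable of the block the grade $(1+\deg P)^{i-1}$. The monomials of $P$ then have distinct grades. Let $aX^{u_0}$ be the term of highest grade; this grade is positive, since $P$ has a zero. Let $\ell$ be one more than the \textbf{length} of $P$, that is, the sum of the absolute values of its coefficients.

We claim that every monomial $X^u$ of grade at most $w$ satisfies
\begin{align*}
a^wX^u=\Theta_u(X,P(X))
\end{align*}
for an integer polynomial $\Theta_u(X,Y)$ of length at most $\ell^w$, whose monomials have grade at most $w$ in $X$ and are not divisible by $X^{u_0}$. If $X^{u_0}$ does not divide $X^u$, take $\Theta_u=a^wX^u$. Otherwise replace one factor $aX^{u_0}$ by $Y-(P-aX^{u_0})$. This lowers the grade of every monomial, and the claim follows by induction on $w$.

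In block $j$ we can use a single $w=w_j\ll d_j$ for all our monomials. The lengths are then $e^{O(d_jh_j/N)}=e^{O(D/N)}$. A monomial not divisible by $X^{u_0}$ has some exponent less than $\deg P$. So only $O(d_j^{t_j-1})$ monomials in $X_j$ occur in the expansions.

Let $F=\sum_{u\in U}f_uX^u$, with unknown integers $f_u$. Multiplying the expansions, we write a fixed non-zero multiple of $F$ as $\Theta(X,P_1,\ldots,P_{r+1})$. The coefficients of $\Theta(X,Y_1,\ldots,Y_{r+1})$ are linear forms in the $f_u$, with integer coefficients of size $e^{O(D/N)}$. We require that every monomial having degree less than $\tau d_j$ in $Y_j$, for all $j$, has coefficient zero. The number of these equations is
\begin{align*}
\ll\prod_{j=1}^{r+1}(\tau d_j)\,d_j^{t_j-1}=\tau^{r+1}\mathcal N .
\end{align*}
By \eqref{eq:slab}, we can compute $\tau$ from $L$ and $c_1$ so that this is at most $|U|/2$. Siegel's lemma~\cite[Lemma~2.9.1]{BG} then gives a solution $F\ne0$ with
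\begin{align}\label{eq:siegel}
\log|F|\ll D/N .
\end{align}
This $F$ lies in the ideal generated over $\rat$ by the powers $P_j^{\lceil\tau d_j\rceil}$. Hence it has index at least $\tau$ at $z$.

\emph{Step 4: vanishing at $y$.} Let $i$ have weight less than $\tau/2$, and put
\begin{align*}
F_i=\frac{X^i\partial^iF}{i!}=\sum_{u\in U}\binom ui f_uX^u .
\end{align*}
Its index at $z$ exceeds $\tau/2$. Let $\xi=y/z-1$, coordinatewise. The binomial theorem gives
\begin{align*}
F_i(y)=\sum_l\xi^l\sum_{u\in U}\binom ul\binom ui f_uz^u .
\end{align*}
The inner sum is the value of $X^l\partial^lF_i/l!$ at $z$, so it vanishes unless $l$ has weight greater than $\tau/2$. For such $l$, the bound \eqref{eq:near} and $d_jh_j=D$ give $|\xi^l|_v\le e^{-\kappa\tau D/2}$. The number of terms, the binomial coefficients and the ratios $|z^u/y^u|_v$ are all at most $e^{O(d_1)}$. Using \eqref{eq:slab} and \eqref{eq:siegel}, we find that $\beta=F_i(y)/x_0\in K$ satisfies
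\begin{align*}
|\beta|_v\le\exp\big(-\kappa\tau D/2+O(\eta D+D/N)\big).
\end{align*}

On the other hand, $\beta$ is a Laurent polynomial in $g_1,\ldots,g_r$ with integer coefficients, exponents of size at most $\eta D$, and length $e^{O(D/N)}$. So $\hgt(\beta)\ll\eta D+D/N$. If $\beta\ne0$, then \eqref{eq:liouville} yields
\begin{align*}
\kappa\tau\ll\tau/c_1+1/N .
\end{align*}
Choose $c_1$ large in terms of $L$. This determines $\tau$, and the last inequality fails once $N$ is large in terms of $\tau$. Hence $\beta=0$, and $F$ has index at least $\tau/2$ at $y$.

\emph{Step 5: conclusion.} The degree of $F$ in $X_j$ is at most $Ld_j$. Apply Theorem~\ref{thm:product} with the degrees $Ld_j$ and $\sigma=\tau/2L$. Its hypothesis holds for large $C$, since $d_j/d_{j+1}=h_{j+1}/h_j\ge C$. By \eqref{eq:siegel}, the resulting polynomial has $\log|R|\ll D/(Nd_j)=h_j/N$. All the constants are computable from $L$.
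\end{proof}

\subsection{From Relations to Smaller Cancellations}
A relation does not contradict anything by itself, but it produces a cancellation in fewer variables, possibly at another place.

\begin{lemma}\label{lem:descent}
Given $L$, and $C$ from Proposition~\ref{prop:relation}, one can compute an integer $A\ge L$ with the following property. Let $B,N'\in\nat$ and $N\ge A^2BN'$. Suppose that an $(L,N)$-cancellation of dimension $t\ge1$ and scale $h$ admits a polynomial $R$ as in \eqref{eq:relation}. Then there is an $(A,B)$-cancellation or an $(A^2B,N')$-cancellation of dimension $t-1$ and scale $h$.
\end{lemma}
\begin{proof}
The implied constants below do not depend on $A$, $B$ or $N'$, and we choose $A$ large compared with them. Let $\mathcal W$ be the finite set of non-zero integer vectors in $[-C,C]^t$.

\emph{Case 1: $\nrm{y^w}\le h/AB$ for some $w\in\mathcal W$.} We may take $w$ primitive. Extend it to a basis $w_1,\ldots,w_{t-1},w$ of $\intg^t$ with entries $O(1)$, and put $y'_i=y^{w_i}$ for $i<t$. Let $\bar u\in\intg^{t-1}$ denote the first $t-1$ coordinates of $u$ in this basis. For $u\in E$ we have $\bar u=O(1)$ and
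\begin{align*}
y^u=\omega_u\,(y')^{\bar u},\qquad\omega_u\in G,\qquad\nrm{\omega_u}\ll h/AB .
\end{align*}
By (C2), distinct $u,u'\in E$ satisfy $\nrm{(y')^{\bar u-\bar u'}}\ge h/2L$. In particular $\bar u\ne\bar u'$.

Put $Q'=\sum_{u\in E}c_u\omega_uX^{\bar u}$. Its coefficients have height at most $h/N+O(h/AB)\le h/B$. We have $Q'(y')=Q(y)$, and the largest monomial changes by a factor $e^{O(h/AB)}$. So (C3) holds with $2L$ in place of $L$. Also $\nrm{y'_i}\ll h$. Thus $Q'$ and $y'$ give an $(A,B)$-cancellation.

\emph{Case 2: $\nrm{y^w}>h/AB$ for all $w\in\mathcal W$.} In particular $\nrm{y_1}>h/AB$. By \eqref{eq:norm}, there is $v'\in\places$ such that the vector $\ell=(\log|y_i|_{v'})_i$ has maximum norm at least $h/(c_0AB)$.

Write $R=\sum R_uX^u$, and let $u_0$ maximise $\langle u,\ell\rangle$ over its support. Put $\theta=h/(c_2AB)$, and let $E_0$ be the set of $u$ in the support with $\langle u_0-u,\ell\rangle\le\theta$. If the vectors $u-u_0$, for $u\in E_0$, spanned $\rel^t$, then Cramer's rule would give $\ell=O(\theta)$. This is false for a suitable constant $c_2\ll1$.

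Hence there is a basis $w_1,\ldots,w_t$ of $\intg^t$, with entries $O(1)$, whose first $t-1$ members generate a lattice containing $E_0-u_0$. Put $y'_i=y^{w_i}$ for $i<t$. Let $Q'$ be $\sum_{u\in E_0}R_uX^{u-u_0}$, rewritten in these $t-1$ coordinates. Its largest monomial at $y'$ has $v'$-adic absolute value $1$. Since $R(y)=0$,
\begin{align*}
|Q'(y')|_{v'}=\Big|\sum_{u\notin E_0}R_uy^{u-u_0}\Big|_{v'}\le e^{O(h/N)-\theta}\le e^{-h/A^2B}.
\end{align*}
The coefficients have height at most $Ch/N\le h/N'$. Condition (C2) holds by the assumption of this case, because distinct elements of $E_0$ differ by a vector in $\mathcal W$. Thus $Q'$ and $y'$ give an $(A^2B,N')$-cancellation.
\end{proof}

\subsection{The Gap Principle}
Put $\mu=r|\places|+1$. The essential point is that $\mu$ does not depend on $L$. An \textbf{$(L,N)$-chain} is a finite sequence of $(L,N)$-cancellations whose scales satisfy $h_{j+1}\ge Nh_j$.

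\begin{proposition}\label{prop:gap}
There is a computable function $\Phi$ such that, for every $L$, no $(L,\Phi(L))$-chain has length $\mu$.
\end{proposition}
\begin{proof}
By recursion on $k$ we define $\Phi_k$ so that no $(L,\Phi_k(L))$-chain of length $\mu$ has dimensions summing to at most $k$. Then $\Phi(L)=\Phi_{\mu L}(L)$ is as required.

Take $\Phi_0(L)=[K:\rat]L+1$. For $k\ge1$, obtain $C$ and $A$ from $L$ as above, and put
\begin{gather*}
B=\Phi_{k-1}(A),\qquad N'=\Phi_{k-1}(A^2B),\\
\Phi_k(L)=\max\{\Phi_0(L),\,C,\,A^2BN'\}.
\end{gather*}
Suppose that there is an $(L,\Phi_k(L))$-chain of length $\mu$ and total dimension at most $k$. All its members have positive dimension, and $r+1$ of them share a place. By Proposition~\ref{prop:relation}, one member admits a relation \eqref{eq:relation}. Replace it by the cancellation from Lemma~\ref{lem:descent}, which has the same scale. We obtain an $(A,B)$-chain or an $(A^2B,N')$-chain of length $\mu$ and total dimension at most $k-1$. Both contradict the choice of $\Phi_{k-1}$.
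\end{proof}

\subsection{Computable Bounds}
The next proof contains the only non-constructive step of the paper.

\begin{proposition}\label{prop:search}
There is a computable function $N(L)$ such that, for every $L$, no $(L,N(L))$-cancellation exists.
\end{proposition}
\begin{proof}
Call an $(L,\Phi(L))$-chain a chain of \emph{level} $L$. The empty chain exists at every level, and no chain has length $\mu$. So there is a largest $k_*\ge0$ such that chains of length $k_*$ exist at infinitely many levels. There is then an $L_*$ such that no chain of level at least $L_*$ has length $k_*+1$. The integers $k_*$ and $L_*$ are built into the following algorithm.

On input $L$, enumerate all finite data until a chain of length $k_*$ and some level $L'\ge\max(L,L_*)$ appears. The search ends, by the choice of $k_*$. Let $h_*$ be the last scale of that chain, or $1$ if it is empty. Output $N(L)=\Phi(L')h_*$.

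An $(L,N(L))$-cancellation would be an $(L',\Phi(L'))$-cancellation of scale at least $\Phi(L')h_*$. It would extend the chain to length $k_*+1$, contrary to the choice of $L_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:units}]
We may assume $\varepsilon\le1$. Here implied constants depend only on $K$ and $G$, and $c_3\ge2$ is a large constant of the same kind. Define
\begin{align*}
T_0=\max(k,\lceil2/\varepsilon\rceil),\qquad T_{l+1}=c_3\,k\,T_l\,N(T_l),
\end{align*}
with $c_3$ an integer. Put $b=1+\max_i\hgt(c_i)$. Let $h$ be the least integer that is at least $T_{k^2}b$ and at least every $\nrm{x_i}$.

For some $l<k^2$, none of the numbers $\nrm{x_i/x_j}$ lies in the interval $(h/T_{l+1},h/T_l]$. As $T_{l+1}\ge2T_l$, the relation $\nrm{x_i/x_j}\le h/T_{l+1}$ is then an equivalence relation on the indices. Choose one $x_i$ from each class, and call these $y_1,\ldots,y_t$. Collecting each class gives
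\begin{align*}
\sum_ic_ix_i=\sum_{a=1}^tc'_ay_a .
\end{align*}
Every $c'_a$ is non-zero, because no subsum vanishes. Moreover $\hgt(c'_a)\ll kh/T_{l+1}$, so $\hgt(c'_a)\le h/N(T_l)$. Similarly,
\begin{align*}
\log\max_i|x_i|_v\le\log\max_a|y_a|_v+h/T_l .
\end{align*}

Suppose that $|\sum c_ix_i|_v\le e^{-\varepsilon h}\max_i|x_i|_v$. Since $\varepsilon\ge2/T_l$, the polynomial $\sum c'_aX_a$ and the point $y$ form a $(T_l,N(T_l))$-cancellation of scale $h$. This is impossible by Proposition~\ref{prop:search}. As $h\le\max_i\nrm{x_i}+(T_{k^2}+1)b$, the theorem holds with $B=T_{k^2}+1$.
\end{proof}

\section{Algorithms for Diagonalisable Systems}
From now on $G$ is split. By Proposition~\ref{prop:reduction}, Theorems~\ref{thm:main} and~\ref{thm:multiple} follow from the next statement. For the claim about Positivity, note that the companion matrix of a simple recurrence is diagonalisable.

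\begin{theorem}\label{thm:systems}
Solvability of systems in $s$ variables is decidable in each of these cases:
(a)~$s\le1$;
(b)~$G_+$ has rank one;
(c)~$G_+$ has rank two and $G_1$ is trivial.
\end{theorem}

\subsection{Lower Bounds for Power Sums}
A \textbf{slice} of $\intg^s$ is the solution set of one equation $\langle w,n\rangle=c$, with $w\in\intg^s$ non-zero and $c\in\intg$. A non-empty slice is a coset of a subgroup of rank $s-1$. So a system restricted to it is a system in $s-1$ variables.

\begin{proposition}\label{prop:slices}
Given a non-zero power sum $f$ in $s\ge1$ variables and a rational $\varepsilon>0$, one can compute finitely many slices outside which
\begin{align*}
|f(n)|\ge e^{-\varepsilon|n|}\max_{\chi\in\supp f}|\chi(n)| .
\end{align*}
\end{proposition}
\begin{proof}
Any bounded set is covered by finitely many slices. So it suffices to prove the bound up to a computable positive factor, for every $\varepsilon$.

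First let the coefficients be rational. Suppose that some subsum of $f$ vanishes at $n$, and take a minimal one. It has at least two terms. Divide it by $\chi'(n)$, for one of its characters $\chi'$. Put $x_\chi=\chi(n)/\chi'(n)$ and $H=\max\nrm{x_\chi}$, where $\chi$ runs over the subsum. As $x_{\chi'}=1$, by \eqref{eq:norm} there is a place $v$ at which the largest and smallest of the numbers $\log|x_\chi|_v$ differ by at least $H/c_0$.

Move a smallest term to the other side of the equation. What remains has no vanishing subsum, and it has the same largest $|x_\chi|_v$. Theorem~\ref{thm:units}, with precision $1/2c_0$, now bounds $H$ computably. For $\chi\ne\chi'$, some exponent of $x_\chi$ is a non-zero integer linear form in $n$, and its absolute value is at most $H$. Hence $n$ lies on one of finitely many computable slices.

Outside these slices no subsum vanishes. Since $\nrm{\chi(n)}=O(|n|)$, Theorem~\ref{thm:units} for the usual absolute value gives the bound.

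Now let the coefficients generate a field of degree $q$. Power sums are Laurent polynomials in a basis of the character group $\operatorname{Hom}(\intg^s,G)\cong\intg^{rs}$. Let $\tilde f$ be the product of the $q$ conjugates of $f$, where only the coefficients are conjugated. It is non-zero and has rational coefficients. All the factors have the same support, so the Newton polytope of $\tilde f$ is $q$ times that of $f$.

Put $W(n)=\max_{\chi\in\supp f}|\chi(n)|$. As $\log|\chi(n)|$ is linear in $\chi$, the corresponding maximum for $\tilde f$ is $W(n)^q$. Also $|\tilde f(n)|\le c\,|f(n)|\,W(n)^{q-1}$, with $c$ computable. So the bound for $\tilde f$ implies the bound for $f$.
\end{proof}

\subsection{Leading Systems}
Consider a system $f_1>0,\ldots,f_k>0$ of strict inequalities in $s\ge1$ variables, with all $f_j$ non-zero. For a character $\chi$, let $\ell_\chi$ be the linear form on $\rel^s$ that extends $\log|\chi|$. For non-zero $\omega\in\rel^s$, let $f_j^\omega$ consist of the terms of $f_j$ for which $\ell_\chi(\omega)$ is largest. It is again a real power sum. We call $f_1^\omega>0,\ldots,f_k^\omega>0$ the \textbf{leading system} at $\omega$. There are only finitely many leading systems.

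In case~(c), let $\rho_1,\rho_2$ be the generators of $G_+$. The number $\beta=\log\rho_2/\log\rho_1$ is transcendental, by the Gelfond--Schneider theorem. Therefore first-order sentences over $\rel$ with parameter $\beta$ are decidable: eliminate the quantifiers, and find the signs of the resulting polynomials at $\beta$ numerically.

\begin{lemma}\label{lem:leading}
In each case of Theorem~\ref{thm:systems}, one can compute all the leading systems, and finitely many slices, with the following property. The original system has a solution if and only if it has a solution on one of the slices or some leading system has a solution.
\end{lemma}
\begin{proof}
There is an $\varepsilon>0$ such that every non-zero $n\in\rel^s$ admits an $\omega$ with
\begin{align}\label{eq:margin}
\ell_\chi(n)\le\max_{\chi'\in\supp f_j^\omega}\ell_{\chi'}(n)-2\varepsilon|n|
\end{align}
for all $j$ and all $\chi\in\supp f_j\setminus\supp f_j^\omega$. Indeed, each unit vector $\omega$ serves, with some margin, for all unit vectors near it, and the unit sphere is compact.

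In case~(a) the unit vectors are $\pm1$. The leading systems and $\varepsilon$ are then found by comparing algebraic numbers. In the other cases, dividing the forms $\ell_\chi$ by the logarithm of a generator of $G_+$ gives them coefficients in $\intg$ or in $\intg[\beta]$. We then find the leading systems, and search for $\varepsilon$, by deciding first-order sentences.

Apply Proposition~\ref{prop:slices} with this $\varepsilon$ to all the sums $f_j^\omega$. Add slices that cover a large ball, so that $e^{\varepsilon|n|}$ exceeds the sum of the absolute values of all coefficients of the $f_j$ outside it. For $n$ outside all the slices, and $\omega$ as in \eqref{eq:margin}, we get
\begin{align*}
|f_j(n)-f_j^\omega(n)|<|f_j^\omega(n)|\qquad(1\le j\le k).
\end{align*}
So if $n$ solves the system, it solves the leading system at $\omega$.

Conversely, let $n_0$ solve the leading system at $\omega$. For $t\in\nat$, let $n(t)$ be $t\omega$ rounded down coordinatewise. The vector $t\omega-n(t)$, together with the numbers $\chi(n(t))/|\chi(n(t))|$ for all characters in the system, stays in a compact set. Pass to a convergent subsequence with gaps tending to infinity, and take successive differences. We obtain $t_i\to\infty$ and $n_i\in\intg^s$ with
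\begin{align*}
n_i-t_i\omega\to0,\qquad\chi(n_i)/|\chi(n_i)|\to1 .
\end{align*}
Let $a_j$ be the largest value of $\ell_\chi(\omega)$ on $\supp f_j$. Then
\begin{align*}
e^{-a_jt_i}f_j(n_0+n_i)\to f_j^\omega(n_0)>0 .
\end{align*}
Hence $n_0+n_i$ solves the original system for large $i$.
\end{proof}

\subsection{Removing a Variable}
We use Kronecker's theorem~\cite[Chapter~III]{Cassels} in two standard forms. First, the powers of a point of the torus $\{z\in\com^k:|z_j|=1\}$ are dense in the subgroup defined by the multiplicative relations of that point. Second, a finitely generated subgroup of a real vector space is dense if the only linear form that takes integer values on it is zero.

\begin{lemma}\label{lem:closure}
Let $\varphi=(\chi_1,\ldots,\chi_k)$ be a tuple of characters such that the forms $\ell_{\chi_j}$ have a common non-zero root in $\rel^s$. In each case of Theorem~\ref{thm:systems}, one can compute a non-zero subgroup $\Lambda\subseteq\intg^s$ and a semialgebraic description of the closure of $\varphi(\Lambda)$ in $(\com^\times)^k$.
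\end{lemma}
\begin{proof}
In case~(a) the forms vanish identically. In case~(b) they are proportional to integer forms. In both cases we can compute a non-zero common root $w\in\intg^s$. Take $\Lambda=\intg w$. Then $\varphi(w)\in G_1^k$, and the relations among its coordinates form the kernel of an integer matrix. A basis of this kernel defines the closure.

In case~(c) we have $\log\varphi(n)=(\log\rho_1)(A+\beta B)n$, for integer matrices $A,B$ acting on columns. The matrix $A+\beta B$ has a non-trivial kernel, and $\beta$ is transcendental. So we can compute $w_0,\ldots,w_q\in\intg^s$, not all zero, with
\begin{align*}
(A+XB)\sum_{i=0}^qw_iX^i=0
\end{align*}
identically in $X$. Let $\Lambda$ be generated by the $w_i$. Put $b_i=Bw_i$ and $b_{-1}=0$. Comparing coefficients gives $b_q=0$ and
\begin{align*}
(A+\beta B)w_i=\beta b_i-b_{i-1}\qquad(0\le i\le q).
\end{align*}
These vectors lie in the real span $V$ of the $b_i$.

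Suppose that a linear form $\xi$ on $V$ takes integer values $k_i$ on them. The sum $\sum_ik_i\beta^i$ telescopes to zero, so all $k_i$ vanish. It follows in turn that $\xi(b_0)=0$, $\xi(b_1)=0$, and so on. Hence $\xi=0$, and $\log\varphi(\Lambda)$ is dense in $V$. The closure of $\varphi(\Lambda)$ is therefore $\exp(V)$. As $V$ is a rational subspace, this set is defined in $\rel_{>0}^k$ by finitely many computable equations $z^w=1$.
\end{proof}

\subsection{Algorithm}
\begin{proof}[Proof of Theorem~\ref{thm:systems}]
The procedure is recursive in $s$. For $s=0$ it compares algebraic numbers. Let $s\ge1$. By recursion, we can decide whether a system has a solution on a given slice.

Conditions on the zero power sum are settled at once. If an equation $f=0$ with $f\ne0$ remains, then all solutions lie on the slices of Proposition~\ref{prop:slices}, and we search those. Otherwise the system consists of strict inequalities. We search the slices of Lemma~\ref{lem:leading}, and it remains to decide each leading system.

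Take the leading system at $\omega$. Divide each $f_j^\omega$ by the positive character $|\chi|$, for some $\chi$ in its support. All the characters that now occur satisfy $\ell_\chi(\omega)=0$. Collect them in a tuple $\varphi$. The system says that $\varphi(n)\in W$, for an open semialgebraic set $W$.

Compute $\Lambda$ and the closure $Z$ of $\varphi(\Lambda)$ by Lemma~\ref{lem:closure}. The set
\begin{align*}
W'=\{x: xz\in W\text{ for some }z\in Z\},
\end{align*}
where products are coordinatewise, is semialgebraic. Since $W$ is open, a coset $n+\Lambda$ contains a solution if and only if $\varphi(n)\in W'$. Choose a subgroup $\Lambda'$ such that $\Lambda\oplus\Lambda'$ has finite index in $\intg^s$. For each of its finitely many coset representatives $n_0$, we must decide whether $\varphi(n_0+n')\in W'$ for some $n'\in\Lambda'$. This is a disjunction of systems in fewer than $s$ variables, so the recursion applies.
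\end{proof}

Proposition~\ref{prop:slices} also supplies the threshold that is missing from the model-checking procedure of~\cite{AKKOW}. We follow their argument.

\begin{corollary}\label{cor:mso}
Let $\Gamma$ have finite rank. Given $M\in\mathcal D(\Gamma)$, a point $\vp\in\rat^d$, semialgebraic sets $\tgt_1,\ldots,\tgt_k$ and a monadic second-order sentence, one can decide whether the sentence holds in $(\nat,<)$ with the predicates $\{n:\vp M^n\in\tgt_i\}$.
\end{corollary}
\begin{proof}
Consider the infinite word that records which predicates hold at each time. By Sem\"enov's theorem~\cite{Sem}, it suffices to compute, for each finite word, an $N$ such that this word either does not occur after position $N$ or occurs in every window of length $N$.

Take $G$ and $q$ as in Proposition~\ref{prop:reduction}, and fix a residue $a$. Whether the finite word occurs at position $qn+a$ depends on the signs of finitely many real power sums in $n$. By Proposition~\ref{prop:slices}, beyond a computable threshold each non-zero sum has the sign of its leading part at $\omega=1$, and that part does not vanish. Let $\gamma$ be the tuple of generators of $G_1$. Beyond the threshold, an occurrence is thus equivalent to $\gamma^n\in W$, for a computable open semialgebraic subset $W$ of the torus.

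If $W$ is empty, there are no late occurrences in this residue class. Otherwise, by density and compactness, the translates $\gamma^{-i}W$ with $0\le i\le N'$ cover the torus for some $N'$. We find $N'$ by Tarski's algorithm, and it bounds the gaps between late occurrences. Combining the residue classes gives $N$.
\end{proof}

Multiple reachability for an arbitrary diagonalisable matrix remains open, even for a fixed one. The arithmetic input, Proposition~\ref{prop:slices}, holds for every $G$ and every number of variables, but Lemma~\ref{lem:closure} does not extend in the same way. For example, the points
\begin{align*}
\big(5^{n_2}3^{-n_3},\ 2^{n_3}5^{-n_1},\ 3^{n_1}2^{-n_2}\big),\qquad n\in\intg^3,
\end{align*}
are dense in the surface $x^{\log2}y^{\log3}z^{\log5}=1$, which is not semialgebraic. Removing a variable then leads to powers with transcendental exponents, to which Theorem~\ref{thm:units} does not apply.

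\begin{thebibliography}{99}

\bibitem{AKKOW} S.~Almagor, T.~Karimov, E.~Kelmendi, J.~Ouaknine, and J.~Worrell. Deciding $\omega$-regular properties on linear recurrence sequences. \emph{Proc. ACM Program. Lang.} 5 (POPL), 2021.

\bibitem{AOW} S.~Almagor, J.~Ouaknine, and J.~Worrell. The semialgebraic orbit problem. In \emph{STACS}, 2019.

\bibitem{BB} P.~Bajpai and M.~A. Bennett. Effective $S$-unit equations beyond three terms: Newman's conjecture. \emph{Acta Arith.} 214, 2024.

\bibitem{BW} A.~Baker and G.~W\"ustholz. Logarithmic forms and group varieties. \emph{J. Reine Angew. Math.} 442 (1993), 19--62.

\bibitem{BGGO} R.~Beigel, W.~Gasarch, J.~Gill, and J.~Owings. Terse, superterse, and verbose sets. \emph{Inform. and Comput.} 103 (1993), 68--85.

\bibitem{Bell} J.~Bell. An undecidable problem in dynamics. arXiv:2610.22123, 2026.

\bibitem{BG} E.~Bombieri and W.~Gubler. \emph{Heights in Diophantine Geometry}. Cambridge University Press, 2006.

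\bibitem{Cassels} J.~W.~S. Cassels. \emph{An Introduction to Diophantine Approximation}. Cambridge University Press, 1957.

\bibitem{DT} M.~Drmota and R.~F. Tichy. \emph{Sequences, Discrepancies and Applications}. Lecture Notes in Math. 1651, Springer, 1997.

\bibitem{Ev84} J.-H. Evertse. On sums of $S$-units and linear recurrences. \emph{Compositio Math.} 53 (1984), 225--244.

\bibitem{Ev95} J.-H. Evertse. An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma. \emph{Acta Arith.} 73 (1995), 215--248.

\bibitem{EF} J.-H. Evertse and R.~G. Ferretti. A further improvement of the Quantitative Subspace Theorem. \emph{Ann. of Math.} 177 (2013), 513--590.

\bibitem{Fal} G.~Faltings. Diophantine approximation on abelian varieties. \emph{Ann. of Math.} 133 (1991), 549--576.

\bibitem{FW} G.~Faltings and G.~W\"ustholz. Diophantine approximations on projective spaces. \emph{Invent. Math.} 116 (1994), 109--138.

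\bibitem{Jones} J.~P. Jones. Universal Diophantine equation. \emph{J. Symbolic Logic} 47 (1982), 549--571.

\bibitem{KKNOW} T.~Karimov, E.~Kelmendi, J.~Nieuwveld, J.~Ouaknine, and J.~Worrell. The power of Positivity. In \emph{LICS}, 2023.

\bibitem{KKOW} T.~Karimov, E.~Kelmendi, J.~Ouaknine, and J.~Worrell. Multiple reachability in linear dynamical systems. In \emph{LICS}, 2025, 651--663. arXiv:2403.06515.

\bibitem{KLNOW} T.~Karimov, F.~Luca, J.~Nieuwveld, J.~Ouaknine, and J.~Worrell. The decidability of Presburger arithmetic expanded with powers. In \emph{SODA}, 2025. arXiv:2407.05191.

\bibitem{LOW} F.~Luca, J.~Ouaknine, and J.~Worrell. Conjectural decidability of the Skolem Problem. arXiv:2607.15510, 2026.

\bibitem{Nou} A.~Noubissie. On quantitative aspects of ideal membership certificate and GCD inequality for polynomials evaluated at almost units. arXiv:2611.11341, 2026.

\bibitem{OpenAI} OpenAI. Hilbert's tenth problem over the rational numbers. Preprint, github.com/openai/math, 2026.

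\bibitem{OWlow} J.~Ouaknine and J.~Worrell. Positivity problems for low-order linear recurrence sequences. In \emph{SODA}, 2014.

\bibitem{OWsimple} J.~Ouaknine and J.~Worrell. On the Positivity Problem for simple linear recurrence sequences. In \emph{ICALP}, 2014.

\bibitem{OWult} J.~Ouaknine and J.~Worrell. Ultimate Positivity is decidable for simple linear recurrence sequences. In \emph{ICALP}, 2014.

\bibitem{PS} A.~J. van der Poorten and H.~P. Schlickewei. Additive relations in fields. \emph{J. Austral. Math. Soc. Ser. A} 51 (1991), 154--170.

\bibitem{Rem} G.~R\'emond. Sur les sous-vari\'et\'es des tores. \emph{Compositio Math.} 134 (2002), 337--366.

\bibitem{RV} M.~Ru and P.~Vojta. Schmidt's subspace theorem with moving targets. \emph{Invent. Math.} 127 (1997), 51--65.

\bibitem{Sem} A.~L. Sem\"enov. Logical theories of one-place functions on the set of natural numbers. \emph{Math. USSR-Izv.} 22 (1984), 587--618.

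\bibitem{Sun} Z.-W. Sun. On Hilbert's tenth problem over the integers with few unknowns. arXiv:2609.01594, 2026.

\bibitem{Tarski} A.~Tarski. \emph{A Decision Method for Elementary Algebra and Geometry}. University of California Press, 1951.

\bibitem{Vojta} P.~Vojta. Siegel's theorem in the compact case. \emph{Ann. of Math.} 133 (1991), 509--548.

\end{thebibliography}

\end{document}
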